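\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nodal domains without quantum ergodicity]{Counting nodal domains on non-positively curved surfaces with boundary, without quantum ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jung and Zelditch proved that on a non-positively curved surface with concave boundary, the number $N(\phi_j)$ of nodal domains of Dirichlet or Neumann eigenfunctions tends to infinity along a subsequence of density one. We give a short proof that uses no quantum ergodicity, no improved sup norm bounds and no reflected rays. The proof does not need concavity, and it shows that for every $\theta<\frac12$ one has $N(\phi_j)\ge\lambda_j^{\theta}$ for almost all $j$, where $\lambda_j^2$ is the eigenvalue. In particular it applies to every smooth bounded plane domain.
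\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a compact connected smooth Riemannian surface whose boundary is smooth and non-empty. We fix either the Dirichlet or the Neumann condition, and any real orthonormal basis $\{\phi_j\}$ of $L^2(M)$ with
\[
-\Delta\phi_j=\lambda_j^2\phi_j,\qquad 0\le\lambda_1\le\lambda_2\le\cdots .
\]
The nodal domains of $\phi_j$ are the components of $\{\phi_j\ne0\}$ in the interior of $M$. Their number $N(\phi_j)$ is finite by Courant's theorem. A statement holds for \emph{almost all} $j$ if it holds on a subset of $\N$ of natural density one.

The purpose of this article is to give a simpler proof of the following theorem.

\begin{theorem}[Jung--Zelditch \cite{JZ}]\label{thm:JZ}
Let $M$ be obtained from a closed surface $X$ of curvature $K\le0$ by removing finitely many disjoint smooth geodesically convex obstacles. Then $N(\phi_j)\to\infty$ as $j\to\infty$ in a set $A\subset\N$ of density one.
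\end{theorem}

The shape of the obstacles plays no role in our argument, and a rate of growth comes at no extra cost. Thus Theorem \ref{thm:JZ} is a special case of the next result.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected surface with $K\le0$, and let $M\subset X$ be a compact connected domain with smooth non-empty boundary. For every $0<\theta<\frac12$,
\[
N(\phi_j)\ge\lambda_j^{\theta}\qquad\text{for almost all } j.
\]
\end{theorem}

Smooth bounded plane domains are included, since they lie in flat tori. As in \cite{JZ}, the nodal domains are detected on the boundary.

\begin{definition}
Let $\nu$ be the outward unit normal. The \emph{Cauchy data} of $\phi_j$ is the function $\phi_j^b=\phi_j|_{\partial M}$ in the Neumann case, and $\phi_j^b=\lambda_j^{-1}\partial_\nu\phi_j|_{\partial M}$ in the Dirichlet case.
\end{definition}

Jung and Zelditch also give a criterion with no curvature assumption. It is not needed for Theorem \ref{thm:JZ}, but for completeness we include a short proof in \S\ref{sec:erg}. That proof, and no other, quotes the interior quantum ergodicity theorem.

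\begin{theorem}[Jung--Zelditch \cite{JZ}]\label{thm:erg}
If the billiard flow of $M$ is ergodic and $\|\phi_j^b\|_{L^\infty}=o(\lambda_j^{1/2})$, then $N(\phi_j)\to\infty$ as $j\to\infty$ in a set of density one.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

For $\lambda\ge1$ put $J(\lambda)=\{j:\lambda<\lambda_j\le2\lambda\}$. By Weyl's law $\#J(\lambda)\sim c\lambda^2$, and a set $S\subset\N$ has density zero as soon as $\#(S\cap J(\lambda))=o(\lambda^2)$. Constants $C$ never depend on $j$ or $\lambda$.

The topological part of the proof is the following form of Euler's inequality.

\begin{lemma}\label{lem:top}
Suppose that $\phi_j^b$ is alternately positive and negative at $2p\ge2$ cyclically ordered points of one component of $\partial M$. Then $N(\phi_j)\ge p+\chi(M)$.
\end{lemma}

The analytic part consists of two estimates for $\|\phi_j^b\|_{L^1}$, the norm being taken on $\partial M$. The first holds on every surface. It says that, on average, an eigenfunction with boundedly many nodal domains has $\|\phi_j^b\|_{L^1}\lesssim\lambda_j^{-1/2+\varepsilon}$.

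\begin{proposition}\label{prop:upper}
For every $0<\alpha<\frac12$,
\[
\sum_{j\in J(\lambda)}N(\phi_j)^{-2\alpha}\,\|\phi_j^b\|_{L^1}^2\le C_\alpha\lambda^{2-2\alpha}.
\]
\end{proposition}

The second says that $\|\phi_j^b\|_{L^1}$ is rarely much smaller than $\lambda_j^{-1/4}$.

\begin{proposition}\label{prop:lower}
Let $M\subset X$ be as in Theorem \ref{thm:main}, and let $S\subset\N$. If
\begin{equation}\label{eq:small}
\sum_{j\in S\cap J(\lambda)}\|\phi_j^b\|_{L^1}^2=o(\lambda^{3/2})\qquad(\lambda\to\infty),
\end{equation}
then $S$ has density zero.
\end{proposition}

The theorem comes from the gap between the exponents $\frac12$ and $\frac14$.

Here is the idea behind Proposition \ref{prop:lower}. Extend $\phi_j$ by zero to a function $w_j$ on $X$, and let $P=\sqrt{-\Delta_X}$. By Green's formula, the second derivative of $t\mapsto\langle e^{it(P-\lambda_j)}w_j,w_j\rangle$ is essentially a quadratic form in $\phi_j^b$. Since $X$ has no conjugate points, this form is weakly $O(\lambda_j^{1/2}\|\phi_j^b\|_{L^1}^2)$ for $t>0$. A bounded function with zero second derivative is constant, so under \eqref{eq:small} the $w_j$ are approximate eigenfunctions of the closed surface $X$. They vanish outside $M$, and almost every geodesic leaves $M$, so there are few of them.

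\subsection{Related work}

Counting nodal domains through sign changes on a curve, and detecting these by comparing $\int|\phi|$ with $|\int\phi|$, goes back to Ghosh--Reznikov--Sarnak \cite{GRS} and Jung--Zelditch \cite{JZ1,JZ}. We keep this framework. The proof in \cite{JZ} combines the ergodicity of dispersing billiards \cite{KSS}, quantum ergodicity of Cauchy data \cite{GL,HZ,Bu}, a Kuznecov asymptotic formula \cite{HHHZ}, and a sup norm bound obtained from the Melrose--Taylor parametrix \cite{SoZ}.

Hezari \cite{He} showed that ergodicity gives the sup norm bound for almost all $j$, and so removed that hypothesis from Theorem \ref{thm:erg}. For surfaces with a reflection, Jang and Jung \cite{JJ} replaced the Kuznecov formula and the sup norm bound by a positivity argument; see Zenz \cite{Zen} for a quantitative development. Their argument can also be fed with quantum ergodicity of Cauchy data, and this is the shortest earlier route to Theorem \ref{thm:JZ} that we know. All these routes need the ergodicity of the billiard, its quantization, and the passage from the interior to the boundary.

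Our proof of Theorem \ref{thm:main} omits these three steps. On $M$ it uses only Weyl's and Courant's theorems, elliptic regularity and Sobolev inequalities. On $X$ it uses the textbook facts listed in \S\ref{sec:wave}. Its one dynamical input, Lemma \ref{lem:dyn}, is weaker than that of \cite{JZ}.

Several tools are borrowed. Lemma \ref{lem:kernel} is B\'erard's estimate \cite{Be}, and \eqref{eq:kuz} is the easy upper bound in the Kuznecov formula. Extension by zero, and the Rellich argument of \S\ref{sec:erg}, appear in \cite{GL,Bu}; for the latter see also \cite{JJ}. The Hilbert--Schmidt count in \S\ref{sec:count} is modelled on the usual proof of quantum ergodicity. We have not found Propositions \ref{prop:upper} and \ref{prop:lower}, or Theorem \ref{thm:main}, in the literature.

\section{Geodesics on the ambient surface}

In \S\S2, 3 and 5, $M\subset X$ is as in Theorem \ref{thm:main}. We write $G^t$ for the geodesic flow of $X$, which ignores $\partial M$, and $\pi:S^*X\to X$ for the projection. The Liouville probability measure is $dL$.

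\begin{lemma}\label{lem:dyn}
For almost every $z\in S^*X$, the geodesic $\pi G^tz$ meets the open set $X\setminus M$.
\end{lemma}

\begin{proof}
By Gauss--Bonnet, either $X$ is flat or $\chi(X)<0$. A flat $X$ is covered by a flat torus, on which almost every line is dense. On a closed connected smooth surface with $K\le0$ and $\chi(X)<0$, the flow $G^t$ is ergodic for $dL$. This is due to Hopf \cite{Hop} when $K<0$, and is \cite[Theorem 1.1]{RRW} in general. The set of $z$ in the statement is invariant, open and non-empty, so it has full measure.
\end{proof}

\begin{remark}
The lemma is trivial when the horizon is finite. It is also immediate from the ergodicity of the billiard flow, which is the dynamical input of \cite{JZ}: the geodesics that stay in $M$ form an invariant set for that flow, and its complement has positive measure. So for Theorem \ref{thm:JZ} one may quote that input in place of the recent preprint \cite{RRW}. We prefer \cite{RRW} because it needs no condition on the horizon or on $\partial M$.
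\end{remark}

\section{The wave group of the ambient surface}\label{sec:wave}

Let $P=\sqrt{-\Delta_X}$, and let $\{e_k\}$ be a real orthonormal basis of $L^2(X)$ with $Pe_k=\mu_ke_k$. We use three standard facts about closed surfaces; see \cite[\S29.1]{Ho} and \cite[Chapters 4 and 5]{So}.

\begin{enumerate}
\item[(a)] The kernel of $e^{itP}$ is a Lagrangian distribution of order $-\frac14$ on $\R\times X\times X$, associated with the graph of the geodesic flow.
\item[(b)] (Egorov's theorem.) For $\zeta\in C^\infty(X)$, the operator $\zeta_t=e^{-itP}\zeta e^{itP}$ is classical pseudodifferential of order zero, with principal symbol $\zeta\circ\pi\circ G^{-t}$.
\item[(c)] (Local Weyl law.) If $Q$ is classical pseudodifferential of order zero with principal symbol $q$, then
\[
\lim_{\mu\to\infty}\mu^{-2}\sum_{\mu_k\le\mu}\|Qe_k\|^2=\frac{\Area(X)}{4\pi}\int_{S^*X}|q|^2\,dL .
\]
\end{enumerate}

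\begin{lemma}\label{lem:kernel}
Let $h\in C_0^\infty((0,\infty))$ and $\rho(\tau)=\int h(t)e^{it\tau}dt$. For $\lambda\ge1$ and $a,b\in\{0,1\}$, the kernel $E_\lambda(x,y)=\sum_k\rho(\mu_k-\lambda)e_k(x)e_k(y)$ satisfies
\[
|\nabla_x^a\nabla_y^bE_\lambda(x,y)|\le C_h\lambda^{\frac12+a+b}.
\]
\end{lemma}

\begin{proof}
Since $K\le0$, every exponential map is a local diffeomorphism. So over $t>0$ the Lagrangian in (a) is locally one half of the conormal bundle of a smooth hypersurface $t=r(x,y)$, where $r=|\exp_y^{-1}x|$ for a local branch of $\exp_y^{-1}$. For $t$ near the support of $h$, the kernel of $e^{itP}$ is therefore a smooth function plus finitely many terms
\[
\int_0^\infty e^{i\omega(t-r(x,y))}\,u(t,x,y,\omega)\,d\omega ,
\]
with $u$ a symbol of order $-\frac14+\frac54-\frac12=\frac12$. To obtain $E_\lambda$, multiply by $h(t)e^{-it\lambda}$ and integrate in $t$. After integration by parts in $t$, the smooth function contributes $O(\lambda^{-\infty})$, and each of the other terms contributes at most
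\[
C\int_0^\infty(1+\omega)^{1/2}(1+|\omega-\lambda|)^{-4}\,d\omega\le C\lambda^{1/2}.
\]
Each derivative in $x$ or $y$ raises the order of $u$ by one, and so costs a factor $\lambda$.
\end{proof}

\section{Mean square bounds for the Cauchy data: Proof of Proposition \ref{prop:upper}}

\begin{lemma}\label{lem:bessel}
For all $f\in L^2(\partial M)$, $x\in M$ and $y\in\partial M$,
\begin{gather}
\sum_{j\in J(\lambda)}\Big|\int_{\partial M}f\phi_j^b\,ds\Big|^2\le C\lambda\|f\|_{L^2}^2,\label{eq:kuz}\\
\sum_{j\in J(\lambda)}\phi_j(x)^2\le C\lambda^2,\qquad \sum_{j\in J(\lambda)}\phi_j^b(y)^2\le C\lambda^2.\label{eq:point}
\end{gather}
\end{lemma}

\begin{proof}
Let $(c_j)_{j\in J(\lambda)}$ be a unit vector, and let $V$ be a smooth vector field on $M$ extending $\nu$. Let $F$ be either $\sum c_j\phi_j$ or $V\sum c_j\lambda_j^{-1}\phi_j$. One of these two functions restricts to $\sum c_j\phi_j^b$ on $\partial M$. Elliptic regularity gives $\|F\|_{H^m(M)}\le C\lambda^m$ for $m=0,1,2$. By the trace and Sobolev inequalities,
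\[
\|F\|_{L^2(\partial M)}^2\le C\|F\|_{L^2}\|F\|_{H^1}\le C\lambda,\qquad
\sup_M|F|^2\le C\|F\|_{L^2}\|F\|_{H^2}\le C\lambda^2 .
\]
Now pair $F$ with $f$, or evaluate it at a point, and take the supremum over $(c_j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
It suffices to treat one component $\gamma$ of $\partial M$. Denote Fourier coefficients on the circle $\gamma$ by $\hat f(k)$, and put $\|f\|_{H^s}^2=\sum_k(1+|k|)^{2s}|\hat f(k)|^2$.

Cut $\gamma$ once between each two consecutive points of a longest alternating sequence for $\phi_j^b$. This gives a function $\sigma:\gamma\to\{\pm1\}$ with $\sigma\phi_j^b=|\phi_j^b|$; if there is no such sequence, $\sigma$ is constant. By Lemma \ref{lem:top}, $\sigma$ has at most $R=CN(\phi_j)$ jumps, where we may take $R\ge1$. Use Parseval's identity for $|k|\le R$, and $|\hat\sigma(k)|\le CR/|k|$ for $|k|>R$. As $\alpha<\frac12$, we get
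\[
\|\sigma\|_{H^\alpha}^2\le CR^{2\alpha}+CR^2\sum_{|k|>R}|k|^{2\alpha-2}\le C_\alpha R^{2\alpha}.
\]
Hence
\[
\|\phi_j^b\|_{L^1(\gamma)}^2=\Big(\int_\gamma\sigma\phi_j^b\,ds\Big)^2\le C_\alpha N(\phi_j)^{2\alpha}\|\phi_j^b\|_{H^{-\alpha}}^2 .
\]
Finally, apply \eqref{eq:kuz} to each frequency $|k|\le\lambda$, and \eqref{eq:point} to the remaining ones together:
\[
\sum_{j\in J(\lambda)}\|\phi_j^b\|_{H^{-\alpha}}^2\le C\lambda\sum_{|k|\le\lambda}(1+|k|)^{-2\alpha}+\lambda^{-2\alpha}\sum_{j\in J(\lambda)}\|\phi_j^b\|_{L^2(\gamma)}^2\le C_\alpha\lambda^{2-2\alpha}.\qedhere
\]
\end{proof}

\section{Extension by zero: Proof of Proposition \ref{prop:lower}}

Assume \eqref{eq:small}. Let $w_j\in L^2(X)$ equal $\phi_j$ on $M$ and $0$ elsewhere. The $w_j$ are orthonormal. Let $m_j$ be the spectral measure of $w_j$ for the operator $P-\lambda_j$, and let $m^\lambda$ be the average over $S$:
\[
m_j=\sum_k\langle w_j,e_k\rangle^2\,\delta_{\mu_k-\lambda_j},\qquad m^\lambda=\lambda^{-2}\sum_{j\in S\cap J(\lambda)}m_j .
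\]
Each $m_j$ is a probability measure on $\R$. The mass of $m^\lambda$ is $\lambda^{-2}\#(S\cap J(\lambda))\le C$, and we must show that it tends to zero.

\subsection{The measures $m^\lambda$ are tight}\label{sec:tight}

Let $\psi$ be smooth with compact support in the interior of $M$. Then
\[
\|(P-\lambda_j)\psi\phi_j\|\le\lambda_j^{-1}\|(P^2-\lambda_j^2)\psi\phi_j\|=\lambda_j^{-1}\|2\nabla\psi\cdot\nabla\phi_j+\phi_j\Delta\psi\|\le C_\psi
\]
for $j\in J(\lambda)$. Splitting $w_j=\psi w_j+(1-\psi)w_j$ gives, for $T>0$,
\[
m_j(|\tau|>T)^{1/2}\le C_\psi T^{-1}+\|(1-\psi)\phi_j\|_{L^2(M)}.
\]
Square, sum over $j$, and use \eqref{eq:point}:
\[
m^\lambda(|\tau|>T)\le CC_\psi^2T^{-2}+C\int_M(1-\psi)^2\,dA ,
\]
with $C$ independent of $\psi$. The right side does not depend on $\lambda$. It is made as small as we please by choosing first $\psi$ and then $T$.

\subsection{The measures $m^\lambda$ concentrate at the origin}

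We claim that
\begin{equation}\label{eq:quasi}
\lim_{\lambda\to\infty}\int|e^{it\tau}-1|^2\,dm^\lambda(\tau)=0\qquad\text{for every }t\in\R.
\end{equation}
Green's formula on $M$ gives
\[
\frac{\mu_k^2-\lambda_j^2}{\lambda_j}\,\langle w_j,e_k\rangle=\int_{\partial M}\phi_j^b\,De_k\,ds,
\]
where $De=e$ in the Dirichlet case and $De=-\lambda_j^{-1}\partial_\nu e$ in the Neumann case. Take $h$ and $\rho$ as in Lemma \ref{lem:kernel}. Square this identity, multiply by $\rho(\mu_k-\lambda_j)$, and sum over $k$:
\[
\int\tau^2\Big(2+\frac{\tau}{\lambda_j}\Big)^2\rho(\tau)\,dm_j(\tau)=\int_{\partial M}\int_{\partial M}D_xD_yE_{\lambda_j}(x,y)\,\phi_j^b(x)\phi_j^b(y)\,ds(x)\,ds(y).
\]
The left side is $4\int\tau^2\rho\,dm_j+O(\lambda_j^{-1})$, because $\rho$ is a Schwartz function. The right side is $O(\lambda_j^{1/2}\|\phi_j^b\|_{L^1}^2)$ by Lemma \ref{lem:kernel}. Summing over $j\in S\cap J(\lambda)$ and using \eqref{eq:small}, we find that $\int\tau^2\rho\,dm^\lambda\to0$.

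Let $m$ be a weak limit of $m^\lambda$ along a sequence $\lambda\to\infty$, and put $\Phi(t)=\int e^{it\tau}dm(\tau)$. For every $h\in C_0^\infty((0,\infty))$,
\[
\int h''(t)\Phi(t)\,dt=-\int\tau^2\rho(\tau)\,dm(\tau)=0 .
\]
So $\Phi$ is affine on $(0,\infty)$. It is bounded and continuous on $\R$, hence $\Phi(t)=\Phi(0)$ for $t\ge0$. Thus
\[
\int|e^{it\tau}-1|^2\,dm=2\Phi(0)-2\operatorname{Re}\Phi(|t|)=0 .
\]
By tightness, every sequence $\lambda\to\infty$ has a subsequence along which $m^\lambda$ converges against all bounded continuous functions. This proves \eqref{eq:quasi}.

\subsection{Counting}\label{sec:count}

Choose $\zeta\in C^\infty(X)$ with $0\le\zeta\le1$ and $\{\zeta=1\}=M$. Then $(1-\zeta)w_j=0$, so
\begin{equation}\label{eq:zeta}
\|(1-\zeta_t)w_j\|^2=\|(1-\zeta)(e^{itP}-e^{it\lambda_j})w_j\|^2\le\int|e^{it\tau}-1|^2\,dm_j .
\end{equation}
Enumerate the rationals as $t_1,t_2,\dots$, fix $n$, and put $Q=\zeta_{t_1}\cdots\zeta_{t_n}$. Let $\Pi$ be the spectral projection of $P$ onto $[0,3\lambda]$. Since each $\zeta_t$ has norm at most one,
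\[
1=\|w_j\|\le\|Q\Pi w_j\|+r_j,\qquad r_j=\|(1-\Pi)w_j\|+\sum_{i=1}^n\|(1-\zeta_{t_i})w_j\| .
\]
For $j\in J(\lambda)$ we have $\|(1-\Pi)w_j\|^2\le m_j(\tau>\lambda)$. So \S\ref{sec:tight}, \eqref{eq:quasi} and \eqref{eq:zeta} show that $\sum_{j\in S\cap J(\lambda)}r_j^2=o(\lambda^2)$. As the $w_j$ are orthonormal, $\sum_j\|Q\Pi w_j\|^2$ is at most the squared Hilbert--Schmidt norm of $Q\Pi$. Therefore
\[
\#(S\cap J(\lambda))\le2\sum_{\mu_k\le3\lambda}\|Qe_k\|^2+o(\lambda^2).
\]
By (b) and (c), with $C$ independent of $n$,
\[
\limsup_{\lambda\to\infty}\frac{\#(S\cap J(\lambda))}{\lambda^2}\le C\int_{S^*X}\prod_{i=1}^n\zeta(\pi G^{-t_i}z)^2\,dL(z).
\]
By Lemma \ref{lem:dyn}, for almost every $z$ the function $t\mapsto\zeta(\pi G^{-t}z)$ is bounded by a constant less than $1$ on some interval. That interval contains infinitely many $t_i$, so the product tends to $0$ as $n\to\infty$. By dominated convergence, so does the integral. This proves Proposition \ref{prop:lower}.\qed

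\section{Proofs of the theorems}

\subsection{Proof of Theorems \ref{thm:JZ} and \ref{thm:main}}

Let $S=\{j:N(\phi_j)<\lambda_j^\theta\}$. Since $\theta<\frac12$, there is $\alpha<\frac12$ with $2\alpha(1-\theta)>\frac12$. By Proposition \ref{prop:upper},
\[
\sum_{j\in S\cap J(\lambda)}\|\phi_j^b\|_{L^1}^2\le C\lambda^{2\alpha\theta}\lambda^{2-2\alpha}=o(\lambda^{3/2}).
\]
By Proposition \ref{prop:lower}, $S$ has density zero. This is Theorem \ref{thm:main}, and Theorem \ref{thm:JZ} follows with $A=\N\setminus S$.\qed

\subsection{Proof of Theorem \ref{thm:erg}}\label{sec:erg}

We use the interior quantum ergodicity theorem of Zelditch and Zworski \cite{ZZ}, which holds for both boundary conditions (see \cite[Theorem 2 and Remark 2.1]{Bu}). It provides a set $A_0$ of density one along which $\langle Q\phi_j,\phi_j\rangle$ tends to the Liouville mean over $S^*M$ of the principal symbol of $Q$. Here $Q$ is any classical pseudodifferential operator of order zero whose kernel has compact support in the interior. In particular, along $A_0$,
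\begin{equation}\label{eq:QE}
\phi_j^2\,dA\to\frac{dA}{\Area(M)},\qquad \lambda_j^{-2}\,d\phi_j\otimes d\phi_j\,dA\to\frac{g\,dA}{2\Area(M)}
\end{equation}
weakly in the interior. In each limit both sides have total mass one (after taking the trace, in the second). So no mass accumulates at $\partial M$, and \eqref{eq:QE} holds against test functions and tensors continuous on all of $M$.

Fix an arc $\beta\subset\partial M$, a non-zero $f\ge0$ in $C_0^\infty(\beta)$, and a smooth vector field $V$ equal to $f\nu$ on $\partial M$. Drop the index $j$ for a moment. The divergence theorem for $2(V\phi)\nabla\phi+(\lambda^2\phi^2-|\nabla\phi|^2)V$ is Rellich's identity
\[
\int_{\partial M}f\big((\partial_\nu\phi)^2-(\partial_s\phi)^2+\lambda^2\phi^2\big)ds=\int_M\big(2\langle\nabla_{\nabla\phi}V,\nabla\phi\rangle+(\lambda^2\phi^2-|\nabla\phi|^2)\dv V\big)dA .
\]
For either boundary condition, the left side is at most $\lambda^2\int f(\phi^b)^2ds$. By \eqref{eq:QE}, the right side divided by $\lambda^2$ tends to $\int_M\dv V\,dA/\Area(M)=\int f\,ds/\Area(M)>0$. Thus $\int f(\phi_j^b)^2ds\ge c>0$ for all large $j\in A_0$.

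If such a $\phi_j^b$ does not take both signs on $\beta$, then
\[
\Big|\int f\phi_j^b\,ds\Big|=\int f|\phi_j^b|\,ds\ge c\,\|\phi_j^b\|_{L^\infty}^{-1}.
\]
By \eqref{eq:kuz}, the number of these $j$ in $J(\lambda)$ is at most $C\lambda\max_{j\in J(\lambda)}\|\phi_j^b\|_{L^\infty}^2=o(\lambda^2)$. So $\phi_j^b$ takes both signs on $\beta$ for almost all $j$.

Apply this to $2p$ disjoint arcs of one boundary component. Lemma \ref{lem:top} gives $N(\phi_j)\ge p+\chi(M)$ for almost all $j$. As $p$ is arbitrary, the Ces\`aro means of $1/N(\phi_j)$ tend to zero. A bounded non-negative sequence with this property tends to zero along a set of density one \cite[Theorem 1.20]{W}.\qed

\subsection{The topological argument: Proof of Lemma \ref{lem:top}}

We need nothing about the local structure of the nodal set. Let $y_1,\dots,y_{2p}$ be the given points on the component $\gamma$. On the interior of a small half-disc about $y_i$, the function $\phi_j$ has a strict sign. This is the sign of $\phi_j^b(y_i)$ in the Neumann case, and the opposite sign in the Dirichlet case. So each $y_i$ is attached to one nodal domain, and consecutive points are attached to different ones.

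Let $n\le N(\phi_j)$ be the number of domains that occur. In each of them draw a piecewise smooth tree that meets $\partial M$ exactly at the attached points, these being leaves. The trees are disjoint. Their union with $\gamma$ has Euler characteristic $n-2p$, and so does a closed regular neighbourhood $W$ of this union in $M$.

The boundary of $W$ consists of $\gamma$ and some further circles. Each of these runs alternately along a tree and along one of the $2p$ arcs $y_iy_{i+1}$ of $\gamma$, and each arc is followed exactly once. No circle follows just one arc, since $y_i$ and $y_{i+1}$ lie on different trees. So there are at most $p$ circles. As $M$ is connected, each component of $\overline{M\setminus W}$ has one of these circles in its boundary, and hence has Euler characteristic at most $1$. We conclude that
\[
\chi(M)=\chi(W)+\chi(\overline{M\setminus W})\le(n-2p)+p\le N(\phi_j)-p.\qed
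\]

\begin{thebibliography}{HHHZ}

\bibitem[Be]{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977), 249--276.

\bibitem[Bu]{Bu} N. Burq, \emph{Quantum ergodicity of boundary values of eigenfunctions: a control theory approach}, Canad. Math. Bull. 48 (2005), 3--15; arXiv:math/0301349.

\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993), 559--607.

\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.

\bibitem[HHHZ]{HHHZ} X. Han, A. Hassell, H. Hezari and S. Zelditch, \emph{Completeness of boundary traces of eigenfunctions}, Proc. London Math. Soc. 111 (2015), 749--773.

\bibitem[HZ]{HZ} A. Hassell and S. Zelditch, \emph{Quantum ergodicity of boundary values of eigenfunctions}, Comm. Math. Phys. 248 (2004), 119--168.

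\bibitem[He]{He} H. Hezari, \emph{Quantum ergodicity and $L^p$ norms of restrictions of eigenfunctions}, Comm. Math. Phys. 357 (2018); arXiv:1606.08066.

\bibitem[Hop]{Hop} E. Hopf, \emph{Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung}, Ber. Verh. S\"achs. Akad. Wiss. Leipzig 91 (1939), 261--304.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem[JJ]{JJ} S. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018), 303--318; arXiv:1505.02548.

\bibitem[JZ]{JZ} J. Jung and S. Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. 364 (2016), 813--840; arXiv:1401.4520.

\bibitem[JZ1]{JZ1} J. Jung and S. Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom. 102 (2016), 37--66.

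\bibitem[KSS]{KSS} A. Kr\'amli, N. Sim\'anyi and D. Sz\'asz, \emph{Dispersing billiards without focal points on surfaces are ergodic}, Comm. Math. Phys. 125 (1989), 439--457.

\bibitem[RRW]{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz and W. Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

\bibitem[So]{So} C. D. Sogge, \emph{Hangzhou Lectures on Eigenfunctions of the Laplacian}, Ann. of Math. Studies 188, Princeton University Press, 2014.

\bibitem[SoZ]{SoZ} C. D. Sogge and S. Zelditch, \emph{Sup norms of Cauchy data of eigenfunctions on manifolds with concave boundary}, Comm. Partial Differential Equations 42 (2017).

\bibitem[W]{W} P. Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.

\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996), 673--682.

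\bibitem[Zen]{Zen} P. Zenz, \emph{Quantitative nodal domain count for Maa\ss\ forms}, arXiv:2610.31857.

\end{thebibliography}

\end{document}
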